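\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\def\mn{\medskip\noindent}
\def\ep{\epsilon}
\def\TT{\mathbb{T}}
\def\ZZ{\mathbb{Z}}
\def\cA{\mathcal{A}}
\def\cC{\mathcal{C}}
\def\cJ{\mathcal{J}}
\def\cL{\mathcal{L}}
\def\cR{\mathcal{R}}
\def\sP{\mathsf{P}}
\def\bp{\bar p}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title{The Critical Window for the Contact Process\\ on Random Regular Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
On a random $d$-regular graph with $n$ vertices, the contact process dies in logarithmic time if $\lambda<\lambda_1$ and lives for an exponential time if $\lambda>\lambda_1$, where $\lambda_1$ is the threshold for global survival on the $d$-regular tree. We describe the transition between these regimes for every $d\ge3$. There is a critical window of width $n^{-1/2}$ around $\lambda_1$. Inside it, when time and the number of infected vertices are divided by $\sqrt n$, the process converges to a logistic Feller diffusion started from infinity, and the extinction time converges to the time at which the diffusion hits 0. If $\lambda=\lambda_1+\ep$ with $n^{-1/2}\ll|\ep|\ll1$, the extinction time is asymptotic to a constant times $|\ep|^{-1}\log(\ep^2n)$ when $\ep<0$, and is $\ep^{-1}\exp(\Theta(\ep^2n))$ when $\ep>0$. The results hold on all regular expanders with few short cycles. The main tool is a spectral gap for the critical process on the tree.
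\end{abstract}

\section{Introduction}

The contact process, introduced by Harris \cite{Harris}, models an infection that confers no immunity. Each infected vertex of a graph recovers at rate 1, and infects each healthy neighbor at rate $\lambda$. The state is the set of infected vertices, and a superscript will indicate the initial set.

Let $\TT$ be the tree in which every vertex has degree $d\ge3$, let $o$ be its root, and write $\eta_t$ for the process on $\TT$. Pemantle \cite{Pem} discovered that there are two critical values,
\begin{align*}
\lambda_1&=\inf\{\lambda:P(\eta^o_t\ne\emptyset\hbox{ for all }t)>0\},\\
\lambda_2&=\inf\{\lambda:P(o\in\eta^o_t\hbox{ at arbitrarily large times})>0\}.
\end{align*}
His work, together with that of Liggett \cite{Lig96} and Stacey \cite{Sta}, shows that $\lambda_1<\lambda_2$ for all $d\ge 3$. The standard reference is \cite{Lig99}.

On a finite graph the infection always disappears, and the epidemic threshold can only be seen in how long this takes. Our subject is the way the extinction time passes from short to long on a sparse random graph.

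\subsection{Results for the tree}

By submultiplicativity the growth rate
$$
r=r(\lambda)=\lim_{t\to\infty}\frac1t\log E|\eta^o_t|=\inf_{t>0}\frac1t\log E|\eta^o_t|
$$
exists. We will use the following two facts.

\mn
{\bf Morrow, Schinazi, and Zhang \cite{MSZ}.} {\it At $\lambda=\lambda_1$ the process dies out, and $\sup_tE|\eta^o_t|<\infty$.}

\mn
{\bf Liggett \cite[Section I.4]{Lig99}, Swart \cite[Theorem 1.2]{Swart}.} {\it The function $r$ is continuous, and $r(\lambda_1)=0$.}

\medskip
Wu \cite{Wu} and Schonmann \cite{Sch} verified the triangle condition on trees. By the work of Barsky and Wu \cite{BW}, this gives mean-field exponents in the sense of bounds up to constant factors. A scaling limit requires the constants themselves, and our first result provides them.

\begin{theorem}\label{tree}
There are $\chi,\sigma,\beta\in(0,\infty)$, depending only on $d$, such that at $\lambda=\lambda_1$
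$$
E|\eta^o_t|\to\chi\quad\hbox{and}\quad E|\eta^o_t|^2/t\to\chi\sigma^2\quad\hbox{as $t\to\infty$},
$$
and $r(\lambda)\sim\beta(\lambda-\lambda_1)$ as $\lambda\to\lambda_1$.
\end{theorem}

\subsection{Finite graphs}

Let $\xi_t$ be the process on a graph $G_n$ with $n$ vertices, and let $T_n$ be its extinction time when all vertices are infected initially. On an interval of $\ZZ$, Durrett and Liu \cite{DL} and Durrett and Schonmann \cite{DS} showed that $T_n$ is logarithmic below the critical value and exponential above it. The same dichotomy holds on random regular graphs.

\mn
{\bf Mourrat and Valesin \cite{MV}, see also Lalley and Su \cite{LS}.} {\it Let $G_n$ be a random $d$-regular graph. If $\lambda<\lambda_1$ there is a $C$ with $P(T_n\le C\log n)\to1$. If $\lambda>\lambda_1$ there is a $c>0$ with $P(T_n\ge e^{cn})\to1$.}

\medskip
Much of the later work concerns the location of the threshold when degrees vary. Huang and Durrett \cite{HD} proved that it vanishes on Galton-Watson trees with subexponential offspring distributions, and Bhamidi, Nam, Nguyen, and Sly \cite{BNNS} proved the converse. For the configuration model, results of Nam, Nguyen, and Sly \cite{NNS} and Jahnel, L\"uchtrath, and M\"onch \cite{JLM} show that exponentially long survival begins at the threshold of the limiting tree.

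These theorems do not describe the threshold itself. As Huang and Durrett point out, it is not even clear what the critical value of a graph with $n$ vertices should mean, since one has to decide how long is long. To settle this one needs to know the size of $T_n$ at criticality, and how far $\lambda$ must move to change it.

On an interval, Durrett, Schonmann, and Tanaka \cite{DST} proved polynomial upper and lower bounds at criticality, with different powers. On the complete graph, where $|\xi_t|$ is a birth and death chain, Dolgoarshinnykh and Lalley \cite{DoLa} found a diffusion limit on the scale $\sqrt n$, and Foxall \cite{Fox} gave the asymptotics of the extinction time in all regimes. For percolation on random regular graphs the critical window was found by Nachmias and Peres \cite{NP}. As far as we know, the order of $T_n$ at criticality has not been determined before for a sequence of graphs of bounded degree.

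\subsection{The critical window}

Let $G_n$ be a simple $d$-regular graph with $n$ vertices, and let $\sP$ be the transition matrix of its random walk. Let $q_k$ be the probability that a nonbacktracking walk, started at a uniformly chosen vertex, is back at its starting point after $k$ steps. We assume that there are $\varrho<1$ and $\kappa>0$, independent of $n$, such that

\medskip
(H1) 1 is a simple eigenvalue of $\sP$, and all the others lie in $[-\varrho,\varrho]$,

(H2) $q_k\le n^{-1/2-\kappa}$ for all $k\ge1$.

\mn
A random $d$-regular graph has both properties with high probability, as we check in Section 3. The graphs $G_n$ are fixed from now on.

Given $z\in\mathbb R$ and a Brownian motion $w_t$, consider the logistic Feller diffusion
\begin{equation}\label{sde}
dX_t=\Big(\beta zX_t-\frac{\sigma^2}{2\chi}X_t^2\Big)dt+\sigma\sqrt{X_t}\,dw_t .
\end{equation}
The solution $X^x$ started at $x$ is unique and is increasing in $x$. As $x\to\infty$ it converges to a process $X^\infty$ that is finite and continuous on $(0,\infty)$, and that is absorbed at 0 at a time $T\in(0,\infty)$. See Lambert \cite{Lam}. Our main result is the following.

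\begin{theorem}\label{window}
Assume (H1) and (H2), and suppose that $\sqrt n(\lambda_n-\lambda_1)\to z$. Start with all vertices infected. Then
$$
\big(|\xi_{t\sqrt n}|/\sqrt n\big)_{t>0}\Rightarrow(X^\infty_t)_{t>0}
$$
in the sense of finite dimensional distributions. Moreover $T_n/\sqrt n\Rightarrow T$ and $ET_n/\sqrt n\to ET$. In particular, at $\lambda=\lambda_1$,
$$
ET_n\sim\frac{\pi^{3/2}}{\sigma^2}\sqrt{\frac{\chi n}{2}}.
$$
\end{theorem}

\noindent
The limit depends on the graph only through $d$. It has the same form as on the complete graph, which corresponds to $\chi=\beta=1$ and $\sigma^2=2$. The next result connects the window with the logarithmic and exponential phases.

\begin{theorem}\label{outside}
Assume (H1) and (H2). Let $\lambda_n=\lambda_1+\ep_n$, where $\ep_n\to0$ and $\ep_n^2n\to\infty$.

\mn
(a) If $\ep_n<0$ then $|r(\lambda_n)|T_n-\log(\ep_n^2n)$ is tight. Hence $\beta|\ep_n|T_n/\log(\ep_n^2n)\to1$ in probability.

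\mn
(b) There are $c,C\in(0,\infty)$ such that if $\ep_n>0$ then
$$
P\big(\exp(c\ep_n^2n)\le\ep_nT_n\le\exp(C\ep_n^2n)\big)\to1.
$$
\end{theorem}

\noindent
Thus a critical value for $G_n$ is meaningful to precision $n^{-1/2}$ and no further, and to that precision it equals $\lambda_1$. Our proofs use the symmetry of $\TT$, and they do not cover graphs with varying degrees.

The difficulty in Theorem \ref{window} is one of precision. There are of order $\sqrt n$ infected vertices, lying in small clusters inside which they interact strongly, and we have to find a drift of order 1. To do this we replace $|A|$ by a weight $H(A)$ that is invariant to first order. It is modeled on an eigenfunction $h$ of the process on the tree, which is dual to the eigenmeasures of Swart \cite{Swart} and Sturm and Swart \cite{SS}. We prove that convergence to $h$ is exponentially fast, by the classical method of Doeblin and Fortet \cite{DF}. Self-duality then turns the second order term in the drift into the second moment of the process on the tree. This is why $\sigma^2$ appears twice in \eqref{sde}. The general plan, of averaging out the local structure to obtain a diffusion for the total mass, is familiar from the voter model on finite graphs \cite{CCC}.

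Section 2 contains the work on the tree, including the proof of Theorem \ref{tree}. In Section 3 we expand hitting probabilities to second order. Theorem \ref{window} is proved in Section 4, and Theorem \ref{outside} in Section 5.

\section{Results for the tree}

Increasing $\varrho$ if necessary, we assume $2\sqrt{d-1}/d<\varrho<1$. The letters $c,C$ denote positive constants that may change from line to line. They do not depend on $n$, $\lambda$, or the sets involved. We write $|x-y|$ for distance in $\TT$, $U_R(x)$ for the ball of radius $R$, and $\cA$ for the adjacency matrix.

We use the graphical representation, with its recovery marks, arrows, and paths. We also use its standard consequences \cite{Lig99,BG}: additivity, self-duality, Harris' inequality, and the BK inequality. The last says that the probability that given pairs of space-time points are joined by disjoint paths is at most the product of the individual connection probabilities.

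Let $\cL$ be the generator, let $\omega(x,B)$ be the rate at which $x$ changes state in configuration $B$, and put $\Delta_x\Phi(B)=\Phi(B\cup\{x\})-\Phi(B\setminus\{x\})$. Suppose $|\Delta_x\Phi|\le1$ for all $x$, and let $\Phi_u(B)=E\Phi(\eta^B_u)$. Additivity gives $|\Delta_x\Phi_u|\le E|\eta^x_u|$. The process $\Phi_{t-s}(\eta_s)$, $s\le t$, is a martingale with predictable quadratic variation
\begin{equation}\label{qv}
\int_0^s\sum_x\omega(x,\eta_u)\big(\Delta_x\Phi_{t-u}(\eta_u)\big)^2du .
\end{equation}
The same holds on $G_n$.

\mn
{\bf Radial kernels.} A kernel is a function $K(x,y)\ge0$ that depends only on $|x-y|$. Kernels commute under matrix multiplication. Let $f_k$ be the polynomial for which $f_k(\sP)$ is the $k$-step transition matrix of nonbacktracking walk on any $d$-regular graph, and let $\varphi(k)=f_k(\varrho)$. These are the spherical functions of $\TT$, see \cite[Chapter II]{FN}. They satisfy
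\begin{equation}\label{sph}
(d-1)^{-k/2}\le\varphi(k)\le\min(1,Ce^{-\alpha k}),\qquad|f_k(\mu)|\le\varphi(k)\quad\hbox{for }|\mu|\le\varrho,
\end{equation}
for some $0<\alpha<\log(d-1)$. Define
$$
|K|=\sum_yK(o,y),\qquad\hat K=\sum_yK(o,y)\varphi(|o-y|),\qquad K(B,B')=\sum_{y\in B,\,y'\in B'}K(y,y').
$$
Regarding $\varphi$ as a kernel, we have $K\varphi=\hat K\varphi$. So $\hat K$, like $|K|$, is multiplicative, and the Schur test gives $K(B,B')\le\hat K\sqrt{|B||B'|}$. We write $K_{>R}$ for the restriction of $K$ to distances larger than $R$, and $\hat K_{>R}$ for its transform.

Let $\tau_t(x,y)=P(y\in\eta^x_t)$. If two paths lead from $o$ to distinct points $y,y'$, consider the last time they are together. The BK inequality gives the usual tree-graph bound \cite{AN,BW}
\begin{equation}\label{split}
P(y,y'\in\eta^o_t)\le\lambda\int_0^t\sum_{x\sim x'}\tau_{t-s}(o,x)\big[\tau_s(x,y)\tau_s(x',y')+\tau_s(x,y')\tau_s(x',y)\big]ds,
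\end{equation}
where the sum is over ordered pairs. Let $W_t(y,y')=E|\eta^y_t\cap\eta^{y'}_t|$ for $y\ne y'$, and $W_t(y,y)=0$. Summing \eqref{split} over the starting point and using duality,
\begin{equation}\label{merge}
W_t\le2\lambda\int_0^t|\tau_{t-s}|\,\tau_s\cA\tau_s\,ds .
\end{equation}

\begin{lemma}\label{basic}
There are an interval $I$ with $\lambda_1$ in its interior, a $c_0>0$, and a kernel $W$ with $\hat W<\infty$, such that for all $\lambda\in I$, $t\ge0$, and finite $B$,
$$
\hat\tau_t\le Ce^{-c_0t},\qquad|r|\le c_0/4,\qquad c|B|\le e^{-rt}E|\eta^B_t|\le C|B|,\qquad e^{-rt}W_t\le W.
$$
\end{lemma}

\begin{proof}
For the first bound we follow Stacey \cite{Sta}. At $\lambda_1$,
$$
\hat\tau_t\le|U_R(o)|P(\eta^o_t\ne\emptyset)+Ce^{-\alpha R}E|\eta^o_t|,
$$
so $\hat\tau_t\to0$ by \cite{MSZ}. Choose $t_0$ with $\hat\tau_{t_0}<1$. This persists for slightly larger $\lambda$, and $\tau_{s+t}\le\tau_s\tau_t$ gives exponential decay. The second bound follows from the continuity of $r$.

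Let $m_t=e^{-rt}|\tau_t|\ge1$ and $m^*_t=\max_{s\le t}m_s$. By \eqref{merge}, $\hat W_t\le Ce^{rt}m^*_t$. Keep each point of $B$ with probability $\theta$. The Bonferroni inequality gives
\begin{equation}\label{thin}
E|\eta^B_t|\ge e^{rt}(\theta m_t-C\theta^2m_t^*)|B|.
\end{equation}
This holds for every $B$, so it can be iterated, and the definition of $r$ forces $\theta m_t-C\theta^2m^*_t\le1$. Taking $\theta$ small, and $t>0$ with $m_t=m^*_t$, we see that $m_t$ is bounded. With a smaller $\theta$, \eqref{thin} now gives the lower bound on $E|\eta^B_t|$. Finally, take $W=C\int_0^\infty e^{c_0s/4}\tau_s\cA\tau_s\,ds$, computed at the right endpoint of $I$.
\end{proof}

From now on $\lambda\in I$. Let $\ep_R=\hat W_{>R}$, which tends to 0 as $R\to\infty$.

\mn
{\bf The eigenfunction.} A {\it functional} is a real function $\Psi$ on the finite subsets of $\TT$ that is invariant under automorphisms and has $\Psi(\emptyset)=0$. A kernel $K$ {\it controls} $\Psi$ if
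$$
|\Psi(B\cup B')-\Psi(B)-\Psi(B')|\le K(B,B')\quad\hbox{whenever }B\cap B'=\emptyset.
$$
Put
$$
\|\Psi\|_0=\sup_B|\Psi(B)|/|B|,\qquad\|\Psi\|=\|\Psi\|_0+\inf\{\hat K:K\hbox{ controls }\Psi\},
$$
and $S_t\Psi(B)=e^{-rt}E\Psi(\eta^B_t)$. Let $N(B)=|B|$.

By Lemma \ref{basic} and a diagonal argument, $t^{-1}\int_0^tS_sN\,ds$ converges pointwise along a subsequence to a functional $h=h_\lambda$. It satisfies $S_th=h$, so $\cL h=rh$, and $c|B|\le h(B)\le C|B|$. Since $\Delta_xS_tN(B)=e^{-rt}E|\eta^x_t\setminus\eta_t^{B\setminus\{x\}}|$, each $S_tN$ has the following properties, and hence so does $h$. It is increasing and submodular, it is controlled by $W$, and
\begin{equation}\label{hloc}
0\le\Delta_xh\le C,\qquad0\le\Delta_xh(B\cap U_R(x))-\Delta_xh(B)\le W_{>R}(x,B).
\end{equation}

The next lemma says that after one unit of time, a positive fraction of any set consists of points that hardly interact with the rest.

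\begin{lemma}\label{iso}
Let $\cJ$ be the set of $x\in B$ such that, during $[0,1]$, no arrow starts or ends in $U_R(x)$, there is no recovery mark at $x$, and every other vertex of $U_R(x)$ has a recovery mark. Then $\cJ\subset\eta^B_1$, $E|\cJ|=c_R|B|$ with $c_R$ bounded away from 0 on $I$, and for every kernel $K$
$$
E\sum_{x\in\cJ}K(x,\eta^B_1\setminus\{x\})\le Cc_R\hat K_{>R}|B|,
$$
where $C$ does not depend on $R$.
\end{lemma}

\begin{proof}
If $x\in\cJ$, then $x$ is the only point of $\eta^B_1$ in $U_R(x)$. The other points are reached by paths that avoid $U_R(x)$, and the existence of such paths is independent of $\{x\in\cJ\}$. So the left side is at most $c_R(K_{>R}\tau_1)(B,B)\le c_R\hat K_{>R}\hat\tau_1|B|$.
\end{proof}

\begin{lemma}[Spectral gap]\label{gap}
If $\|\Psi\|<\infty$, there is a number $\nu(\Psi)$ such that
$$
\|S_t\Psi-\nu(\Psi)h\|_0\le Ce^{-ct}\|\Psi\|\quad\hbox{for all }t\ge0.
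$$
\end{lemma}

\begin{proof}
{\it Step 1. If $K$ controls $\Psi$, then $2e^{-rt}\tau_tK\tau_t+\|\Psi\|_0W$ controls $S_t\Psi$.} Let $B,B'$ be disjoint, $Y=\eta^B_t$, and $Y'=\eta^{B'}_t$. Split $Y\cup Y'$ into $Y$ and $Y'\setminus Y$, and split $Y'$ into $Y\cap Y'$ and $Y'\setminus Y$. This gives
$$
|\Psi(Y\cup Y')-\Psi(Y)-\Psi(Y')|\le\|\Psi\|_0|Y\cap Y'|+2K(Y,Y'\setminus Y).
$$
A path from $B'$ to a point of $Y'\setminus Y$ meets no path from $B$. By the BK inequality, $EK(Y,Y'\setminus Y)\le(\tau_tK\tau_t)(B,B')$, and the claim follows.

\mn
{\it Step 2. If $\Phi\ge0$ is controlled by $K$, then}
\begin{equation}\label{doeblin}
S_1\Phi\ge a_R\big(\Phi(o)/h(o)-C\hat K_{>R}\big)h,
\end{equation}
{\it where $a_R\in(0,1)$ depends only on $R$.} Removing the points of $\cJ$ one at a time, and using $\Phi\ge0$ for what is left,
$$
\Phi(\eta^B_1)\ge|\cJ|\Phi(o)-\sum_{x\in\cJ}K(x,\eta^B_1\setminus\{x\}).
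$$
Lemma \ref{iso} now gives \eqref{doeblin} when its right side is positive. Otherwise there is nothing to prove.

\mn
{\it Step 3.} Let $m_-(t)$ and $m_+(t)$ be the infimum and supremum of $S_t\Psi/h$ over nonempty sets, and let $\osc(t)=m_+(t)-m_-(t)$. Since $S_th=h$, the intervals $[m_-(t),m_+(t)]$ are nested. It is therefore enough to prove $\osc(t)\le Ce^{-ct}\|\Psi\|$.

Subtracting a multiple of $h$, we may assume $\Psi(o)=0$. Let $u=\osc(0)$, so that $|\Psi|\le uh$. Let $K$ control $\Psi$, and put $v=\hat K$. By Step 1, for every $|m|\le u$ the functional $S_t\Psi-mh$ is controlled by a kernel $K'$ with
$$
\hat K'\le C(u+e^{-c_0t}v),\qquad\hat K'_{>R}\le C(\ep_Ru+e^{-c_0t}v).
$$
Apply \eqref{doeblin} to $S_t\Psi-m_-(t)h$ and to $m_+(t)h-S_t\Psi$, and add the results. We get
$$
\osc(t+1)\le(1-a_R)\osc(t)+Ca_R(\ep_Ru+e^{-c_0t}v).
$$
Fix $R$ with $C\ep_R\le1/2$. Replace $\Psi$ by $S_{t+1}\Psi$, minus the multiple of $h$ that makes it vanish at $o$. The new values of $u$ and $v$ satisfy
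$$
u'\le(1-a_R/2)u+Ce^{-c_0t}v,\qquad v'\le Cu+Ce^{-c_0t}v.
$$
When $t$ is large this $2\times2$ matrix has spectral radius less than 1. Iterating completes the proof.
\end{proof}

Clearly $\nu=\nu_\lambda$ is linear, $|\nu(\Psi)|\le C\|\Psi\|_0$, and $\nu(N)=1$, so $h=\lim S_tN$. For fixed $t$, the standard coupling shows that $S_tN$ is continuous in $\lambda$ for the norm $\|\cdot\|_0$. Hence so is $h_\lambda$. The operators $S_t$ are uniformly bounded for $\|\cdot\|_0$. So $S_t\Psi\to\nu(\Psi)h$ also holds, without a rate, when $\Psi$ is a $\|\cdot\|_0$-limit of functionals of finite norm.

We call $\Phi$ {\it local} if $\Phi(B)=\sum_x\psi(x,B\cap U_R(x))$ for some $R$, where $\psi$ is invariant and $\psi(x,\emptyset)=0$. Local functionals have finite norm. We can write
\begin{equation}\label{basis}
\psi(o,B)=\sum_{F\subset U_R(o)}a_F1\{B\cap F\ne\emptyset\}.
\end{equation}
Any two vertices can be exchanged by an automorphism. Using this and duality, $E\Phi(\eta^o_t)=\sum_xE\psi(o,\eta^x_t\cap U_R(o))=\sum_Fa_FE|\eta^F_t|$. Therefore
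\begin{equation}\label{nuloc}
\nu(\Phi)=\sum_Fa_Fh(F)/h(o),
\end{equation}
and this is continuous in $\lambda$.

\begin{lemma}\label{surv}
If $I$ is small enough, then for $\lambda\in I$ and $t\ge1$,
$$
P(\eta^o_t\ne\emptyset)\le C\Big/\int_0^te^{-rs}ds.
$$
\end{lemma}

\begin{proof}
Add recovery marks at rate $\delta\le1$ on $B\times[0,1]$, and call the resulting state at time 1 $\tilde\eta$. Every point of $\cJ$ that receives a new mark is lost. By submodularity, the loss in $h$ is at least the sum over these points of $\Delta_xh(\eta^B_1)\ge h(o)-W(x,\eta^B_1\setminus\{x\})$. Lemma \ref{iso}, with $R$ large and fixed, gives
\begin{equation}\label{extra}
Eh(\tilde\eta)\le e^rh(B)-c\delta|B|.
\end{equation}
The modified graphical representation has relative entropy at most $\delta^2|B|/2$ with respect to the original one. By Jensen's inequality,
$$
\log E\exp(-\theta h(\eta^B_1))\ge-\theta Eh(\tilde\eta)-\delta^2|B|/2.
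$$
Taking $\delta=c\theta$, we find a $c_1\in(0,1/4]$ such that
\begin{equation}\label{lap}
E\exp(-\theta h(\eta^B_1))\ge\exp\big(-(e^r\theta-c_1\theta^2)h(B)\big)\quad\hbox{for }0\le\theta\le1.
\end{equation}
Shrink $I$ so that $|e^r-1|\le c_1$. Let $\theta_0=1$ and $\theta_{k+1}=e^r\theta_k-c_1\theta_k^2$. Then $\theta_k\in(0,1]$ and $1/\theta_{k+1}\ge e^{-r}/\theta_k+c$, so $1/\theta_k\ge c\sum_{j\le k}e^{-rj}$. Iterating \eqref{lap} gives $E\exp(-h(\eta^o_k))\ge\exp(-\theta_kh(o))$. Since $h\ge c$ on nonempty sets, $P(\eta^o_k\ne\emptyset)\le C\theta_k$.
\end{proof}

\begin{lemma}\label{mom}
Let $\cR^B_t=\bigcup_{s\le t}\eta^B_s$. If $rt$ is bounded above, then for each integer $k\ge1$
$$
E|\eta^B_t|^k\le C_k(|B|+t)^k,\qquad E|\cR^B_t|^k\le C_k(|B|+t)^{2k}.
$$
\end{lemma}

\begin{proof}
The jumps of $h(\eta_t)$ are bounded and occur at rate at most $Ch(\eta_t)$. So $\cL h^k\le krh^k+C_kh^{k-1}$, and the first bound follows by induction. The number of infections is a counting process whose compensator is at most $\lambda d\int_0^t|\eta^B_s|ds$. The Burkholder--Rosenthal inequality gives the second bound.
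\end{proof}

\noindent
{\bf Proof of Theorem \ref{tree}.} Let $\chi=h_{\lambda_1}(o)$. The first claim is Lemma \ref{gap} applied to $N$. Define
$$
\Gamma_\lambda(B)=\sum_x\omega(x,B)(\Delta_xh_\lambda(B))^2,\qquad\Xi_\lambda(B)=\sum_{x\in B}\ \sum_{y\sim x,\,y\notin B}\Delta_yh_\lambda(B).
$$
Replacing each $\Delta_xh_\lambda(B)$ by $\Delta_xh_\lambda(B\cap U_R(x))$ produces local functionals. By \eqref{hloc} and the Schur bound, these are within $C\ep_R$ of $\Gamma_\lambda$ and $\Xi_\lambda$ in $\|\cdot\|_0$. It follows that $\nu$ can be applied to $\Gamma_\lambda$ and $\Xi_\lambda$, and that both are $\|\cdot\|_0$-continuous in $\lambda$. Let $\Gamma^R$ be the local version of $\Gamma_{\lambda_1}$, and set
$$
\sigma^2=\nu_{\lambda_1}(\Gamma_{\lambda_1}),\qquad\beta=\nu_{\lambda_1}(\Xi_{\lambda_1}).
$$

We have $\cL h^2=2rh^2+\Gamma_\lambda$. Approximate $\Gamma_\lambda$ by $\Gamma^R$, and use Lemma \ref{gap} and \eqref{nuloc}. This gives
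\begin{equation}\label{h2}
Eh_\lambda(\eta^o_t)^2\sim\chi\sigma^2t\quad\hbox{as }t\to\infty,\ \lambda\to\lambda_1,\ rt\to0.
\end{equation}
Here $\sigma^2>0$, because letting $\theta\to0$ in \eqref{lap} gives $\var h(\eta^B_1)\ge2c_1h(B)$, so that $Eh(\eta^o_k)^2\ge2c_1\chi k$ at $\lambda_1$. Now let $\lambda=\lambda_1$ and $\Psi=N-h$. By \eqref{qv} and Lemma \ref{gap}, $E\Psi(\eta^B_u)^2\le Cu|B|+Ce^{-cu}|B|^2$. Taking $u=\sqrt t$ and $B=\eta^o_{t-u}$ shows that $E\Psi(\eta^o_t)^2=o(t)$. So the second claim follows from \eqref{h2}.

For the third claim, the generator at $\lambda_1$ maps $h_\lambda$ to $r(\lambda)h_\lambda-(\lambda-\lambda_1)\Xi_\lambda$. Under the process at $\lambda_1$, $Eh_\lambda(\eta^o_t)$ is bounded, so the time average of its derivative tends to 0. Hence
$$
r(\lambda)\nu_{\lambda_1}(h_\lambda)=(\lambda-\lambda_1)\nu_{\lambda_1}(\Xi_\lambda),
$$
and $r(\lambda)/(\lambda-\lambda_1)\to\beta$. Finally, by \eqref{extra} the process with infection rate $\lambda_1$ and recovery rate $1+\delta$ has growth rate at most $-c\delta$. Rescaling time, $(1+\delta)r(\lambda_1/(1+\delta))\le-c\delta$, so $\beta>0$. \qed

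\section{Hitting probabilities}

{\bf The hypotheses.} For a random $d$-regular graph, (H1) holds with high probability by Friedman's theorem \cite{Fri}. Given (H1), \eqref{sph} implies $q_k=n^{-1}\,\mathrm{tr}\,f_k(\sP)\le1/n+\varphi(k)$, which is at most $2/n$ when $k\ge C\log n$. For smaller $k$, reveal the pairing of half-edges as the walk proceeds. The walk revisits a vertex within $k$ steps with probability at most $Ck^2/n$. The pairing is simple with probability bounded away from 0, so Markov's inequality gives (H2) with $\kappa=1/4$.

\mn
{\bf Covering maps.} Let $\gamma:\TT\to G_n$ be a random covering map, independent of everything else. That is, $\gamma(o)$ is uniform, and $\gamma$ is extended outward by uniformly chosen bijections between neighbors. Its restriction to a finite subtree is uniform among the locally injective homomorphisms, so its law is invariant under the automorphisms of $\TT$. Along a geodesic it is a stationary nonbacktracking walk.

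Each kernel $K$ projects to a matrix $K^G$ on $G_n$, defined by $K^G(\gamma(x),v)=K(x,\gamma^{-1}(v))$. This is a nonnegative combination of the $f_k(\sP)$, and projection respects products. By (H1) and \eqref{sph}, for $f,g\ge0$,
\begin{equation}\label{proj}
\langle f,K^Gg\rangle\le|K|\,\|f\|_1\|g\|_1/n+\hat K\|f\|_2\|g\|_2 .
\end{equation}

\begin{lemma}\label{mix}
Let $F,F'$ be finite subtrees at distance $k\ge2$. If $E$ and $E'$ are events determined by the restrictions of $\gamma$ to $F$ and to $F'$, then
$$
P(E\cap E')=(1+O(ne^{-\alpha k}))P(E)P(E').
$$
\end{lemma}

\begin{proof}
Let $e,e'$ be the images of the first and last directed edges of the geodesic from $F$ to $F'$. Given $e$ and $e'$, the two restrictions are independent, with laws that depend only on $e$ and on $e'$ respectively. So it suffices to show $P(e'\mid e)=1/(dn)+O(e^{-\alpha k})$.

By \eqref{sph}, the number of nonbacktracking paths of length $k$ between two given vertices is $d(d-1)^{k-1}(1/n+O(e^{-\alpha k}))$. The paths of length $k$ with first edge $(u,v)$ correspond to the paths of length $k-1$ from $v$, with those that begin with $(v,u)$ removed. Iterate this, recalling that $e^\alpha<d-1$. We find that $(d-1)^{k-1}(1/n+O(e^{-\alpha k}))$ paths have a given first edge and a given last vertex. The same argument at the other end finishes the proof.
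\end{proof}

We will use the following standard coupling, see \cite{MV,LS}. Start from a subset of $B$ that $\gamma$ maps bijectively onto $\gamma(B)$. Run the process on $\TT$, but suppress an infection whenever the image of its target is already occupied. The image of this process is $\xi^{\gamma(B)}_t$. Hence
\begin{equation}\label{couple}
\xi^{\gamma(B)}_t\subset\gamma(\eta^B_t),\quad\hbox{with equality if $\gamma$ is injective on }\cR^B_t.
\end{equation}
In particular, the upper bounds on $E|\eta_t|^k$ and $P(\eta_t\ne\emptyset)$ from Section 2 hold on $G_n$.

\mn
{\bf The weight $H$.} In the rest of this section and in Section 4 we assume $\sqrt n(\lambda_n-\lambda_1)\to z$, so that $\sqrt n\,r\to\beta z$. Constants may depend on $z$. Let
$$
M=(\log n)^2,\qquad L=M^3.
$$
For a set $A$ of vertices of $G_n$, put $p=|A|/n$ and $\bp=p+n^{-1/2}$. Define
$$
\Psi_A(B)=P(\gamma(B)\cap A\ne\emptyset),\qquad H(A)=nE\Psi_A(\eta^o_{3M}).
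$$
Then $\Psi_A$ is a functional with $0\le\Delta_x\Psi_A\le p$. Also $0\le\Delta_vH\le|\tau_{3M}|\le C$, so $H(A)\le C|A|$. All estimates below are uniform in $A$.

To expand $E\Psi_A(\eta^B_u)$, for $u\in\{M,2M\}$, order $B$ using independent uniform labels and split $\eta^B_u$ into the pieces
$$
\Pi_b=\eta^b_u\setminus\bigcup_{b'\prec b}\eta^{b'}_u,\qquad b\in B.
$$
Let $E_b=\{\gamma(\Pi_b)\cap A\ne\emptyset\}$, and let $Z$ be the number of $b$ for which $E_b$ occurs. Then
\begin{equation}\label{LQ}
E\Psi_A(\eta^B_u)=\Lambda_u(B)-Q_u(B),\quad\hbox{where }\Lambda_u(B)=EZ\hbox{ and }Q_u(B)=E(Z-1)^+.
\end{equation}

\begin{lemma}\label{pieces}
We have $\|\Lambda_u\|\le Cp$. If $b,b',b''$ are distinct, then
$$
P(E_b)\le Cp,\qquad P(E_b\cap E_{b'})\le C\bp^2,\qquad P(E_b\cap E_{b'}\cap E_{b''})\le C\bp^3.
$$
\end{lemma}

\begin{proof}
First, $P(E_b)\le p|\tau_u|\le Cp$. When two disjoint sets $B,B'$ are combined, each piece can only shrink, and the total number of points lost is $|\eta^B_u\cap\eta^{B'}_u|$. So $pW_u\le CpW$ controls $\Lambda_u$, and $\|\Lambda_u\|\le Cp$.

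Points in different pieces are reached by disjoint paths. By \eqref{sph}, the probability that both $\gamma(y)$ and $\gamma(y')$ lie in $A$ is at most $p^2+p\varphi(|y-y'|)$. The BK inequality gives
$$
P(E_b\cap E_{b'})\le\sum_{y,y'}\tau_u(b,y)\tau_u(b',y')\big(p^2+p\varphi(|y-y'|)\big)\le|\tau_u|^2p^2+\hat\tau_u^2\le C\bp^2 .
$$

For triples, BK gives the bound
$$
\sum_{y,y',y''}\tau_u(b,y)\tau_u(b',y')\tau_u(b'',y'')\,P\big(\gamma(y),\gamma(y'),\gamma(y'')\in A\big).
$$
Let $\ell=\alpha^{-1}\log n$. By the lower bound in \eqref{sph}, the terms in which two of the points are within distance $2\ell$ contribute at most $C(d-1)^{\ell}\hat\tau_u^2\le C\bp^3$. In every other term, one point is at distance at least $\ell$ from the geodesic joining the other two. Two applications of Lemma \ref{mix} then bound the probability by $Cp^3$.
\end{proof}

\begin{lemma}\label{first}
Let $y_A=H(A)/(nh(o))$. For finite $F$ and $2M\le t\le2L$,
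$$
E\Psi_A(\eta^F_t)=y_Ah(F)+O\big(\bp^2(|F|+t)^2\big).
$$
\end{lemma}

\begin{proof}
Use \eqref{LQ} with $u=M$ and $B=\eta^F_{t-M}$. By Lemma \ref{pieces}, $Q_M(B)\le C\bp^2|B|^2$, and Lemma \ref{mom} bounds the mean of this. By Lemma \ref{gap},
$$
E\Lambda_M(\eta^F_{t-M})=e^{r(t-M)}\nu(\Lambda_M)h(F)+O(p|F|e^{-cM}).
$$
Since $|\nu(\Lambda_M)|\le Cp$ and $|r|\le C\bp$, the claim holds with $\nu(\Lambda_M)$ in place of $y_A$. The case $F=\{o\}$, $t=3M$ shows that these two numbers differ by $O(\bp^2M^2)$.
\end{proof}

The next lemma is the source of the logistic drift.

\begin{lemma}\label{second}
As $n\to\infty$,
$$
nE\Psi_A(\eta^o_{3M+L})-H(A)=L\Big(rH(A)-\frac{\sigma^2}{2\chi}\cdot\frac{H(A)^2}{n}\Big)+o(Ln\bp^2)+O(L^4n\bp^3).
$$
\end{lemma}

\begin{proof}
Take $u=2M$, and write $\Lambda,Q$ for $\Lambda_u,Q_u$. By \eqref{LQ}, $E\Lambda(\eta^o_M)=H(A)/n+O(\bp^2M^2)$. By Lemma \ref{gap}, $E\Lambda(\eta^o_{M+L})=e^{rL}E\Lambda(\eta^o_M)+O(pe^{-cM})$. Since $M^2=o(L)$,
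\begin{equation}\label{lin}
E\Psi_A(\eta^o_{3M+L})-\frac{H(A)}n=rL\frac{H(A)}n-EQ(\eta^o_{M+L})+o(L\bp^2)+O(L^2\bp^3).
\end{equation}

It remains to compute $EQ(\eta^o_{M+L})$. Since $\binom Z2-\binom Z3\le(Z-1)^+\le\binom Z2$, Lemma \ref{pieces} gives
$$
Q(B)=\frac12\sum_{b\ne b'}P(E_b\cap E_{b'})+O(\bp^3|B|^3).
$$
We claim that distant terms factor. The expected number of paths from a given vertex that make at least $j$ jumps by time $2M$ is at most $\sum_{i\ge j}(2\lambda dM)^i/i!$. This is at most $e^{-M}$ if $j=CM$ with $C$ large. Define $\Pi'_b$ in the same way as $\Pi_b$, using only paths with fewer than $j$ jumps. With probability at least $1-|B|e^{-M}$ we have $\Pi'_b=\Pi_b$ for all $b$.

The set $\Pi'_b$ lies in $U_j(b)$, and it depends only on the labels and the graphical representation in $U_{3j}(b)$. If $|b-b'|>7j$ then $\Pi'_b$ and $\Pi'_{b'}$ are independent, and Lemma \ref{mix} gives
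$$
P(E_b\cap E_{b'})=P(E_b)P(E_{b'})+O(|B|n^{-2}).
$$
Let $D(B)$ be the number of pairs in $B\times B$ at distance at most $7j$. Using Lemma \ref{pieces} for these pairs, we conclude that
\begin{equation}\label{quad}
Q(B)=\tfrac12\Lambda(B)^2+O(\bp^2D(B))+O(\bp^3|B|^3).
\end{equation}

By \eqref{split} and the lower bound in \eqref{sph},
$$
ED(\eta^o_{M+L})\le C+C\int_0^{M+L}\min\{1,(d-1)^{7j/2}\hat\tau_s^2\}\,ds\le CM.
$$
By \eqref{LQ} and Lemma \ref{first}, $\Lambda(B)=y_Ah(B)+O(\bp^2(|B|+M)^2)$. Put $B=\eta^o_{M+L}$ in \eqref{quad}, and use Lemma \ref{mom} and \eqref{h2}. The result is
$$
EQ(\eta^o_{M+L})=\tfrac12y_A^2\chi\sigma^2L+o(L\bp^2)+O(L^4\bp^3).
$$
Since $h(o)\to\chi$, substituting this into \eqref{lin} proves the lemma.
\end{proof}

\section{Proof of the scaling limit}

We now compute the mean and variance of the change in $H(\xi_t)$ over a time interval of length $L$. Let $x_A=1+|A|/\sqrt n=\sqrt n\,\bp$.

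Fix a finite set $F\subset\TT$, let $\cR=\cR^F_{2L}$, and let $\cC$ be the event that $\gamma$ is not injective on $\cR$. By (H2) and Lemma \ref{mom},
\begin{equation}\label{coll}
E(|\cR|;\cC)\le n^{-1/2-\kappa}E|\cR|^3\le C_Fn^{-1/2-\kappa}L^6 .
\end{equation}
We take $F=\{o\}$ except in Lemma \ref{local}. Let $H_u(A)=EH(\xi^A_u)$, and let $\zeta_u$ be the process on $G_n$ started from $\gamma(\eta^o_{3M})$. By duality,
\begin{equation}\label{Hu}
H_u(A)=nP(\zeta_u\cap A\ne\emptyset).
\end{equation}
For $u\le L$, \eqref{couple} gives $\zeta_u\subset\gamma(\eta^o_{3M+u})$, with equality on $\cC^c$.

\begin{lemma}\label{drift}
We have
$$
H_L(A)-H(A)=L\Big(rH(A)-\frac{\sigma^2}{2\chi}\cdot\frac{H(A)^2}n\Big)+o(L)x_A^3-\mathcal E(A),
$$
where $0\le\mathcal E(A)\le Cn^{1/2-\kappa}L^6$. If $A$ is random and $P(v\in A)\le C/\sqrt n$ for all $v$, then $E\mathcal E(A)\to0$.
\end{lemma}

\begin{proof}
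Let $\mathcal E(A)=nE\Psi_A(\eta^o_{3M+L})-H_L(A)$. The formula is then Lemma \ref{second}. By \eqref{Hu},
$$
0\le\mathcal E(A)\le nP(\cC,\ \gamma(\cR)\cap A\ne\emptyset).
$$
The first bound follows from \eqref{coll}. For random $A$, the mean of the right side is at most $C\sqrt n\,E(|\cR|;\cC)\le Cn^{-\kappa}L^6$.
\end{proof}

A local functional can be evaluated on $G_n$ by setting $\Phi(A)=nE\psi(o,\gamma^{-1}(A)\cap U_R(o))$. For example, $N(A)=|A|$.

\begin{lemma}\label{local}
Let $\Phi$ be a fixed local functional. Uniformly in $2M\le s\le2L$,
$$
E\Phi(\xi^A_s)=\nu_{\lambda_1}(\Phi)H(A)+o(\sqrt n)x_A^2.
$$
\end{lemma}

\begin{proof}
By \eqref{basis} and duality, $E\Phi(\xi^A_s)=n\sum_Fa_FP(\xi_s^{\gamma(F)}\cap A\ne\emptyset)$. By \eqref{couple} and \eqref{coll}, replacing each probability by $E\Psi_A(\eta^F_s)$ changes this by $o(\sqrt n)$. Now use Lemma \ref{first} and \eqref{nuloc}.
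\end{proof}

\begin{lemma}\label{variance}
We have
$$
\var H(\xi^A_L)=L\big(\sigma^2H(A)+o(\sqrt n)x_A^2\big),\qquad E\big(H(\xi^A_L)-H_L(A)\big)^4\le CL^2nx_A^2.
$$
\end{lemma}

\begin{proof}
The martingale $H_{L-s}(\xi_s)$ has bounded jumps, and by \eqref{qv} its quadratic variation is at most $C\int_0^L|\xi_s|ds$. The fourth moment bound follows from the Burkholder--Rosenthal inequality and Lemma \ref{mom}.

For the variance we approximate the integrand in \eqref{qv} by a local functional. Let $u\le L$ and $t=3M+u$. By \eqref{Hu}, $\Delta_vH_u(A)=nP(\zeta_u\cap(A\cup\{v\})=\{v\})$. Compare this with
$$
\Theta_v=nE\sum_{y\in\eta^o_t}1\{\gamma(y)=v,\ \gamma(\eta^o_t\setminus\{y\})\cap A=\emptyset\}.
$$
The two random variables being averaged agree on $\cC^c$, and both are at most $|\cR\cap\gamma^{-1}(v)|$. So \eqref{coll} gives $\sum_v|\Delta_vH_u(A)-\Theta_v|=o(\sqrt n)$.

Let $\tilde A=\gamma^{-1}(A)$. Exchanging $o$ and $y$ by an automorphism and then using duality,
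$$
\Theta_v=E\Big(\big|\eta^o_t\setminus\eta_t^{\tilde A\setminus\{o\}}\big|\ \Big|\ \gamma(o)=v\Big).
$$
Fix $R$, and let $\Theta^R_v$ be the same expression with $\tilde A\cap U_R(o)$ in place of $\tilde A$. Then
$$
0\le\Theta^R_v-\Theta_v\le\big((W_t)_{>R}^G1_A\big)(v).
$$
By \eqref{merge}, $|W_t|\le CL$. So \eqref{proj} shows that the sum of these differences over the vertices $v$ in $A$ or adjacent to $A$ is at most $CL|A|^2/n+C\ep_R|A|$. Also, by Lemma \ref{gap} and the continuity of $h_\lambda$,
$$
\Theta^R_v=\Delta_oh_{\lambda_1}(\tilde A\cap U_R(o))+o(1),
$$
where $\gamma$ is any covering map with $\gamma(o)=v$. The quantities $\Delta_vH_u$, $\Theta_v$, and $\Theta_v^R$ are bounded. Combining the three approximations,
$$
\sum_v\omega(v,A)(\Delta_vH_u(A))^2=\Gamma^R(A)+O(\ep_R|A|)+o(\sqrt n)x_A^2.
$$

Insert this in \eqref{qv} and take expectations. Times before $2M$ contribute $O(M|A|)$, and Lemma \ref{local} applies at later times. Since $\nu_{\lambda_1}(\Gamma^R)=\sigma^2+O(\ep_R)$, we get
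$$
L^{-1}\var H(\xi^A_L)=\sigma^2H(A)+O(\ep_R|A|)+o(\sqrt n)x_A^2 .
$$
The constant in the $O(\cdot)$ term does not depend on $R$, so we can let $R\to\infty$.
\end{proof}

Let $Y_n(t)=H(\xi_{kL})/\sqrt n$, where $k=\lfloor t\sqrt n/L\rfloor$.

\begin{lemma}\label{diff}
Suppose that $P(v\in\xi_0)\le C/\sqrt n$ for all $v$, and that $Y_n(0)$ converges in distribution. Then $Y_n$ converges in distribution, in the Skorokhod topology, to a solution of \eqref{sde}. Moreover, for each $t>0$, $|\xi_{t\sqrt n}|/\sqrt n-Y_n(t)\to0$ in probability.
\end{lemma}

\begin{proof}
The event $\{|\xi_0|>K\sqrt n\}$ has probability at most $C/K$. By conditioning on its complement, passing to subsequences, and finally letting $K\to\infty$, we may assume that $|\xi_0|\le K\sqrt n$. Fix a horizon $t_1$, and let $s\le t_1\sqrt n$. By Lemma \ref{mom}, all moments of $x_{\xi_s}$ are bounded. By duality, $P(v\in\xi_s)\le Cn^{-1/2}E|\xi^v_s|\le C/\sqrt n$.

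Let $\delta=L/\sqrt n$ be the time step. By Lemmas \ref{drift} and \ref{variance}, the conditional mean and variance of the $k$th increment of $Y_n$ are
$$
\delta\Big(\beta zY-\frac{\sigma^2}{2\chi}Y^2+e_k\Big)\quad\hbox{and}\quad\delta(\sigma^2Y+e'_k),
$$
where $Y$ is the current value and $\max_kE(|e_k|+|e'_k|)\to0$. So the two compensators differ from the integrals of the coefficients of \eqref{sde} by amounts that tend to 0 in $L^1$, uniformly on $[0,t_1]$.

There are $O(1/\delta)$ steps, and each centered increment has fourth moment $O(\delta^2)$. So the largest centered increment tends to 0 in $L^4$. The conditional mean and variance at step $k$ are both at most $C\delta x_{\xi_{kL}}^3+Cn^{-\kappa}L^6$ in absolute value, so their maxima over $k$ tend to 0 in $L^2$. These are the conditions of the diffusion approximation theorem \cite[Theorem 7.4.1]{EK}. The limiting martingale problem is well posed by the Yamada--Watanabe theorem. This proves the first claim.

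For the second, choose $k$ with $2M\le s=t\sqrt n-kL\le2L$, and let $A=\xi_{kL}$. Given $A$, the mean of $|\xi_{t\sqrt n}|$ is $H(A)+o(\sqrt n)x_A^2$ by Lemma \ref{local}, and its variance is at most $CL|A|$ by \eqref{qv}. Since the limit of $Y_n$ is continuous, the claim follows.
\end{proof}

\noindent
{\bf Proof of Theorem \ref{window}.} Start with all vertices infected. By duality, \eqref{couple}, and Lemma \ref{surv}, for each $t_0>0$ we have
\begin{equation}\label{dens}
P(v\in\xi_{t_0\sqrt n})=P(\xi^v_{t_0\sqrt n}\ne\emptyset)\le C(t_0)/\sqrt n,
\end{equation}
with $C(t_0)\le C/t_0$ when $t_0\le1$. So $Y_n(t_0)$ is tight, and along subsequences Lemma \ref{diff} applies from time $t_0$ on. It follows that every limit law $\mu$ of $Y_n(t)$ is stochastically smaller than $X^\infty_{t-t_0}$, for all $t_0\in(0,t)$. Letting $t_0\to0$, $\mu$ is smaller than $X^\infty_t$.

For the reverse comparison, let $A_n$ contain each vertex independently with probability $x/\sqrt n$. By Lemmas \ref{gap} and \ref{mom}, and \eqref{coll},
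$$
EH(A_n)=nE\Big(1-(1-x/\sqrt n)^{|\gamma(\eta^o_{3M})|}\Big)=(\chi+o(1))x\sqrt n.
$$
Since $|\Delta_vH|\le C$, the Efron--Stein inequality gives $\var H(A_n)\le Cx\sqrt n$. So Lemma \ref{diff} applies to the process started from $A_n$, with limit $X^{\chi x}$. Since $H$ is increasing, $\mu$ is larger than $X^{\chi x}_t$ for every $x$. Hence $Y_n(t)\Rightarrow X^\infty_t$ for each $t>0$. Another application of Lemma \ref{diff} gives the convergence of the finite dimensional distributions.

For the extinction time, first note that
$$
\limsup P(T_n\le t\sqrt n)\le P(X^\infty_t=0)=P(T\le t).
$$
By \eqref{dens}, a set of size at most $\delta^2\sqrt n$ survives for time $\delta\sqrt n$ with probability at most $C\delta$. Hence
$$
\liminf P(T_n\le(t+\delta)\sqrt n)\ge P(X^\infty_t<\delta^2)-C\delta\ge P(T\le t)-C\delta,
$$
and $T_n/\sqrt n\Rightarrow T$.

With probability at least $1/2$ there are at most $C\sqrt n$ infected vertices at time $\sqrt n$. By \eqref{dens} and Harris' inequality, such a set dies out within a further time $\sqrt n$ with probability at least $(1-C/\sqrt n)^{C\sqrt n}\ge c$. By monotonicity, $P(T_n>2k\sqrt n)\le(1-c)^k$. This gives the convergence of the means.

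When $z=0$, \eqref{sde} has scale density $e^{y^2/2\chi}$ and speed density $2e^{-x^2/2\chi}/(\sigma^2x)$. Substituting $y=ux$,
$$
ET=\int_0^\infty e^{y^2/2\chi}\int_y^\infty\frac{2e^{-x^2/2\chi}}{\sigma^2x}\,dx\,dy
=\frac2{\sigma^2}\sqrt{\frac{\pi\chi}2}\int_0^1\frac{du}{\sqrt{1-u^2}}=\frac{\pi^{3/2}}{\sigma^2}\sqrt{\frac\chi2},
$$
which completes the proof. \qed

\section{Asymptotics outside the window}

In this section $\lambda=\lambda_1+\ep_n$ is as in Theorem \ref{outside}, so $r\sim\beta\ep_n$ and $r^2n\to\infty$. The upper bounds on $T_n$ come from comparison with the tree. For the lower bounds, we show that passing from $\TT$ to $G_n$ costs only a constant factor in the mean.

\begin{lemma}\label{mean}
There is a $c_2>0$ with the following property. Let $m=m_n\ge\sqrt n$, $t=t_n\le\sqrt n$, and $J=\int_0^te^{rs}ds$. Suppose that $mJ\le n$ and $tJ/n\to0$. Then for large $n$, every set $A$ of size $m$ satisfies $E|\xi^A_t|\ge c_2e^{rt}m$.
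\end{lemma}

\begin{proof}
Keep each point of $A$ with probability $\theta$. For each point kept, take a separate copy of $\TT$, and a covering map that sends its root to that point. Let $\eta_s$ be the contact process on this forest, started from the roots. As in \eqref{couple}, suppressing infections gives a process $\eta'_s\subset\eta_s$ that projects bijectively onto a contact process on $G_n$.

Let $\mathcal D_s$ be the number of ordered pairs of points of $\eta_s$ that are not adjacent but have adjacent images. Infections are suppressed at rate at most $\lambda\mathcal D_s$, and each would have increased $h$ by at most $C$. Summing $h$ over the trees and using $\cL h=rh$,
\begin{equation}\label{loss}
e^{-rt}E|\xi^A_t|\ge c\theta m-C\int_0^te^{-rs}E\mathcal D_s\,ds.
\end{equation}

By \eqref{proj}, pairs in different trees contribute at most
$$
\theta^2\langle1_A,(\tau_s\cA\tau_s)^G1_A\rangle\le C\theta^2(e^{2rs}m^2/n+e^{-2c_0s}m)
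$$
to $E\mathcal D_s$. Their contribution to the integral is at most $C\theta^2m(1+mJ/n)\le C\theta^2m$.

By \eqref{split}, pairs in the same tree contribute at most
\begin{equation}\label{same}
C\int_0^t\!\!\int_0^te^{-ru}e^{-rs}\langle\tau^G_u1_A,g_s\rangle\,du\,ds
\end{equation}
to the integral, where, for any $x$ and $\gamma$ with $\gamma(x)=v$,
$$
g_s(v)=\sum_{x'\sim x}\sum_{y,y'}\tau_s(x,y)\tau_s(x',y')1\{y\not\sim y',\ \gamma(y)\sim\gamma(y')\}.
$$
Let $\ell=C\log n$ with $C$ large. For $s\ge\ell$, \eqref{proj} gives
$$
g_s(v)\le(\tau_s\cA\tau_s\cA)^G(v,v)\le Ce^{2rs}/n.
$$
This part of \eqref{same} is therefore at most $CmtJ/n=o(m)$.

If $y\not\sim y'$ and $\gamma(y)\sim\gamma(y')$, then $y$ has the same image as a neighbor of $y'$, and that neighbor is not $y$. So (H2) gives $\|g_s\|_1\le Ce^{2rs}n^{1/2-\kappa}$. The function $\tau^G_u1_A$ is at most $Ce^{ru}$ for all $u$, and by \eqref{proj} it is at most $Ce^{ru}m/n$ for $u\ge\ell$. Since $e^{|r|\ell}=n^{o(1)}$, the part of \eqref{same} with $s\le\ell$ is at most
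$$
n^{1/2-\kappa+o(1)}(1+tm/n)=o(m).
$$
Taking $\theta$ small in \eqref{loss} completes the proof.
\end{proof}

\noindent
{\bf Proof of Theorem \ref{outside}(a).} By duality and Lemma \ref{surv}, $E|\xi_{1/|r|}|\le C|r|n$. By the same lemma, for $t\ge1/|r|$ a single infection survives for time $t$ with probability at most $C|r|e^{rt}$. Hence
$$
P(T_n>1/|r|+t)\le Cr^2ne^{rt}.
$$

For the lower bound, fix $x>0$, and let $m=\lfloor|r|n\rfloor$ and $t=(\log(r^2n)-x)/|r|$. Since $J\le1/|r|$, Lemma \ref{mean} applies. By \eqref{qv}, if $|A|=m$ then
$$
\var|\xi^A_t|\le C\int_0^te^{2r(t-s)}e^{rs}m\,ds\le Cme^{rt}/|r|.
$$
Chebyshev's inequality gives
$$
P(T_n\le t)\le P(\xi^A_t=\emptyset)\le\frac{C}{|r|me^{rt}}\le Ce^{-x}.
$$
The two bounds show that $|r|T_n-\log(r^2n)$ is tight, and $r\sim\beta\ep_n$. \qed

\mn
{\bf Proof of Theorem \ref{outside}(b).} By Lemma \ref{surv}, a single infection survives for time $1/r$ with probability at most $Cr$. So with probability at least $1/2$ there are at most $Crn$ infected vertices at time $1/r$. By Harris' inequality, such a set dies out within a further time $1/r$ with probability at least $(1-Cr)^{Crn}$. Hence $ET_n\le(C/r)\exp(Cr^2n)$, and Markov's inequality gives the upper bound.

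For the lower bound, fix $K\ge1$ with $c_2e^K\ge2$, and let $t=K/r$ and $m=\lfloor re^{-K}n\rfloor$. Constants may now depend on $K$. Lemma \ref{mean} gives $E|\xi^A_t|\ge2m$ whenever $|A|=m$. We use Freedman's inequality \cite{Fre} in the following form. A martingale with jumps bounded by $C$ has probability at most $2e^{-cm/t}$ of moving by $m$ while its predictable quadratic variation is at most $Cmt$.

First apply this to $e^{-rs}h(\eta^B_s)$, where $B$ is a lift of $A$, stopped when $|\eta^B_s|$ reaches a large multiple of $m$. By \eqref{couple}, $\sup_{s\le t}|\xi^A_s|\le Cm$ except with probability $2e^{-cm/t}$. Next apply it to $E(|\xi^A_t|\mid\xi^A_s)$, $s\le t$. By \eqref{qv}, on the event just described its quadratic variation is at most $Cmt$. Since $m/t\ge cr^2n$, we obtain
$$
P(|\xi^A_t|<m)\le4\exp(-cr^2n).
$$
Discarding all but $m$ of the infected vertices at each multiple of $t$, we get $P(T_n\le kt)\le4k\exp(-cr^2n)$. Taking $k=\lfloor\exp(cr^2n/2)\rfloor$ completes the proof. \qed

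\end{document}
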